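\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\arr}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\til}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bim}{\mathfrak{B}}
\newcommand{\si}{\mathsf{s}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Topological dimension and conformal rigidity]{Topological dimension and conformal rigidity of self-similar groups}
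\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $d\ge 2$ be the covering dimension of the limit space of a contracting self-replicating group. Every Ahlfors regular metric in its conformal gauge has dimension at least $d$. We classify the cases of equality, with no assumption on the local topology of the space. The limit dynamical system must be an expanding similarity of a Euclidean orbifold or, for $d=2$, a post-critically finite rational or anti-rational map of the sphere, possibly divided by an involution. The same systems are characterized by the combinatorial Loewner property with exponent $d$. For limit spaces that are manifolds, an upper bound on combinatorial moduli is enough.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group $G$ of automorphisms of the tree of words over a finite alphabet is \emph{self-similar} if each of its elements acts below each vertex as an element of $G$ again. It is \emph{contracting} if, deep enough in the tree, these elements come from one finite set. A contracting group determines a compact \emph{limit space} $\J$ and an expanding branched covering $\si:\J\arr\J$. Post-critically finite rational functions on their Julia sets and expanding endomorphisms of nilmanifolds arise in this way. So do many maps of spaces that are nowhere locally Euclidean, see~\cite{nek:book,nek:dyngroups}.

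Two dimensions of $\J$ have been described in terms of the group. Nekrashevych showed in~\cite{nek:dimension} that the topological dimension $d$ of $\J$ is the least dimension of a contracting model and the asymptotic dimension of the orbital graphs. In~\cite{nek:confdim} he expressed the \emph{conformal dimension} through combinatorial moduli of Schreier graphs. It is the infimum of the dimensions of the Ahlfors regular metrics in the natural quasisymmetry class (the \emph{conformal gauge}) of $\J$. It is at least $d$, since Hausdorff dimension bounds topological dimension. We determine when the gauge contains a regular metric of dimension exactly $d$.

For boundaries of hyperbolic groups the corresponding question was answered by Bonk and Kleiner~\cite{BK:rigidity}: for $d\ge 2$, the boundary is a round sphere and the action is M\"obius. For expanding maps, the results known to us assume the shape of the space in advance. Ha\"issinsky and Pilgrim~\cite{HP:cxc} and Bonk and Meyer~\cite{BM} characterized rational functions among expanding maps of the two-sphere. It is also shown in~\cite{HP:cxc}, using~\cite{MM}, that in dimensions $d\ge3$ a map which is coarsely conformal for a Riemannian metric is of Latt\`es type.

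Our main result, Theorem~\ref{th:main}, concerns all finitely generated contracting self-replicating groups with $d\ge2$. It states that the gauge contains an Ahlfors $d$-regular metric if and only if $\si$ is conjugate to an expanding similarity of a compact Euclidean orbifold, or $d=2$ and $\si$ comes from a post-critically finite rational or anti-rational map whose Julia set is the sphere. In particular, the equality of the two dimensions, when attained, forces $\J$ to be an orbifold.

The theorem also gives a criterion in which no metric has to be found. The same systems are the only ones whose limit spaces have the \emph{combinatorial Loewner property} of~\cite{Kleiner,BourdonKleiner} with exponent $d$. Kleiner conjectured that self-similar spaces with this property are quasisymmetric to Loewner spaces. This is false in general~\cite{AE}. It follows from our theorem that it is true for limit spaces when the exponent is the topological dimension.

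The second result, Theorem~\ref{th:manifolds}, says that if $\J$ is a manifold, then boundedness of the combinatorial $d$-moduli of annuli already characterizes these systems. For the two-sphere, criteria of this kind go back to Cannon's combinatorial Riemann mapping theorem~\cite{Cannon}, see also~\cite{CFKP,BourdonKleiner}. Ours holds in every dimension.

The proof has four steps. We first use dimension theory and discrete $d$-harmonic functions to produce a $d$-regular metric from the combinatorial hypothesis. We then find a Euclidean chart, by a variant of the blow-up arguments of~\cite{DS,BK:rigidity}. The method of Sullivan and Tukia~\cite{Sullivan,Tukia} makes the dynamics conformal outside a singular set. The last step crosses this set, which a priori may be a fractal separating the space. It uses the transfer in cohomology and a Liouville theorem for multivalued maps.

We do not treat $d=1$. Nor do we classify the limit spaces whose conformal dimension equals $d$ without being attained. Example~\ref{ex:tori} shows that the conclusion fails for them.

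\section{Basic definitions and results}

We write $a\asymp b$ if $a/b$ is bounded between two positive constants. The constants $c$ and $C$ may change from line to line. A \emph{continuum} is a compact connected set.

\subsection{Contracting groups}

The facts recalled here can be found in~\cite[Chapters 2 and 3]{nek:book} and~\cite[Section 2]{nek:dimension}.

A self-similar group is given by a set $\bim$ with commuting left and right actions of $G$, where the right action is free and has finitely many orbits. Fix a transversal $\alb$ of these orbits. Then $\alb^n$ is a transversal in $\bim^{\otimes n}$, and we write $g\cdot v=g(v)\cdot g|_v$ for $v\in\alb^n$. We put $\bim^{\otimes0}=G$ and $\bim^*=\bigsqcup_{n\ge0}\bim^{\otimes n}$. The group is \emph{contracting} if there is a finite set containing $g|_v$ for every $g$ and all long enough $v$. The smallest such set is the \emph{nucleus} $\nuke$. The group is \emph{self-replicating} if the left action on $\bim$, and hence on every $\bim^{\otimes n}$, is transitive.

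\emph{Throughout the paper, $G$ is finitely generated, contracting and self-replicating, and acts faithfully on the tree of words.}

The \emph{limit $G$-space} $\X$ is the quotient of $\alb^{-\omega}\times G$ in which $\ldots x_2x_1\cdot g$ and $\ldots y_2y_1\cdot h$ are identified if for every $n$ there is $g_n\in\nuke$ with $g_n\cdot x_n\ldots x_1\cdot g=y_n\ldots y_1\cdot h$. It is locally compact, metrizable, connected and locally connected. The right action of $G$ on it is proper and co-compact. Every point $\xi$ therefore has arbitrarily small \emph{adapted} neighborhoods. These are connected open sets $U$, invariant under the finite stabilizer $G_\xi$, such that $U\cdot g\cap U=\emptyset$ for $g\notin G_\xi$.

Concatenation defines an open surjective map $\xi\mapsto\xi\otimes v$ of $\X$ for every $v\in\bim^*$. For $v,v'\in\bim^{\otimes n}$, we have $\xi\otimes v=\xi'\otimes v'$ if and only if $\xi'=\xi\cdot g$ and $v=g\cdot v'$ for some $g\in G$. Consequently, for any subgroup $H\le G$ this map induces a homeomorphism
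\begin{equation}\label{eq:homeo}
\X/H_v\arr\X/H,\qquad\text{where }H_v=\{g\in G\;:\;g\cdot v\in v\cdot H\}.
\end{equation}

The \emph{limit space} is $\J=\X/G$, with the quotient map $\pi$. Put $\Phi_v(\xi)=\pi(\xi\otimes v)$. By~\eqref{eq:homeo}, $\Phi_v$ identifies $\J$ with $\X/G_v$. The \emph{limit dynamical system} $\si:\J\arr\J$ satisfies $\si^n\circ\Phi_v=\pi$ for all $v\in\bim^{\otimes n}$.

Call a point of $\X$ \emph{free} if its stabilizer is trivial. Denote the set of free points by $\X^0$, and put $\J^0=\pi(\X^0)$.

\begin{lemma}\label{lem:free}
The set $\X^0$ is open and dense, and $\X^0\otimes v\subset\X^0$ for all $v\in\bim^*$. Every point of $\J^0$ has $|\alb|$ preimages under $\si$, all of them in $\J^0$.
\end{lemma}

\begin{proof}
The set is open by properness. There is a word $w$ such that every $g\in\nuke$ satisfies $g(w)\ne w$ or $g|_w=1$. Indeed, this property of $g$ persists when $w$ is extended to the right, and by faithfulness we can achieve it for the elements of $\nuke$ one at a time. It follows from the definition of $\X$ that every point $\ldots wx_n\ldots x_1\cdot g$ is free. These points are dense.

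If $\xi$ is free and $\xi\otimes v\cdot h=\xi\otimes v'$, then $v\cdot h=v'$. This shows that $\xi\otimes v$ is free, and that the preimages $\Phi_x(\xi)$, $x\in\alb$, of $\pi(\xi)$ are distinct.
\end{proof}

\subsection{Visual metrics and tangent spaces}

Let $\til\subset\X$ be the image of $\alb^{-\omega}\times\{1\}$. The sets $\til\otimes w$ for $w\in\bim^{\otimes k}$, and their images in the spaces $\X/H$, are the \emph{tiles of level $k$}. They form a locally finite cover by compact sets, and each is a union of at most $|\alb|$ tiles of the next level.

Let $\ell_H(\xi,\zeta)$ be the supremum of the levels $k\ge0$ at which the images of $\xi$ and $\zeta$ in $\X/H$ lie in intersecting tiles. It is $-\infty$ if there is no such level. We write $\ell$ when $H$ is trivial, so that $\ell_H(\xi,\zeta)=\max_{h\in H}\ell(\xi,\zeta\cdot h)$. On every compact subset of $\X$ the relations $\ell\ge k$ form a basis of neighborhoods of the diagonal.

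For $v\in\bim^{\otimes n}$, the homeomorphism~\eqref{eq:homeo} takes the tiles of level $k$ onto the tiles of level $k+n$. Hence
\begin{equation}\label{eq:ell}
\ell_H(\xi\otimes v,\zeta\otimes v)=\ell_{H_v}(\xi,\zeta)+n
\end{equation}
whenever one of the sides is at least $n$. If $\xi,\zeta$ are close enough to a given free point, the right-hand side is $\ell(\xi,\zeta)+n$ for all $H$ and $v$.

For all small $\alpha>0$ there is a \emph{visual metric} on $\J$, satisfying $|\pi(\xi)-\pi(\zeta)|\asymp e^{-\alpha\ell_G(\xi,\zeta)}$, see~\cite{nek:confdim}. We fix one. Its \emph{conformal gauge} is the class of metrics quasisymmetrically equivalent to it. It does not depend on the choices made.

Fix a connected, relatively compact open set $D\supset\til$. The continua $D_v=\Phi_v(\overline D)$, $v\in\alb^n$, are the \emph{cells of level $n$}. By~\eqref{eq:ell}, the cell $D_v$ has diameter $\asymp e^{-\alpha n}$ and contains the $ce^{-\alpha n}$-neighborhood of the tile $\Phi_v(\til)$. A ball of radius $Re^{-\alpha n}$ meets at most $C(R)$ cells of level $n$. In particular, $\J$ is doubling, and every ball lies in a continuum of comparable diameter.

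\begin{lemma}\label{lem:tangent}
Let $v_j\in\alb^{n_j}$ and $x_j\in\Phi_{v_j}(\til)$. After passing to a subsequence, there exist a subgroup $H\le G$, a proper metric on $L=\X/H$, and an exhaustion of $\X$ by compact sets $C_j$ with the following properties. Here $q:\X\arr L$ is the quotient map.
\begin{enumerate}
\item The formula $\iota_j\circ q=\Phi_{v_j}$ on $C_j$ defines an embedding $\iota_j:q(C_j)\arr\J$, and $e^{\alpha n_j}|\iota_j(z)-\iota_j(z')|\to|z-z'|$ uniformly on compact sets.
\item For every $R$ there is a compact subset of $L$ whose image under $\iota_j$ contains $B(x_j,Re^{-\alpha n_j})$ for all large $j$.
\item We have $|q(\xi)-q(\zeta)|\asymp e^{-\alpha\ell_H(\xi,\zeta)}$ if $\ell_H(\xi,\zeta)\ge0$, and $|q(\xi)-q(\zeta)|\ge c$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any exhaustion $C_j$. We may assume that the groups $G_{v_j}$ converge pointwise to a group $H$, and that $G_{v_j}$ and $H$ have the same intersection with the finite set $\{g:C_j\cdot g\cap C_j\ne\emptyset\}$. Then $\iota_j$ is well defined and injective.

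By~\eqref{eq:ell} and connectivity of $\X$, the pseudometrics $e^{\alpha n_j}|\Phi_{v_j}(\xi)-\Phi_{v_j}(\zeta)|$ are equicontinuous and locally bounded. So we may assume that they converge. Formula~\eqref{eq:ell} gives (3) for the limit, which is therefore a metric on $L$ inducing the quotient topology.

Given $R$, choose a large $k$ and write $v_j=wv_j'$ with $w\in\alb^k$. Then $B(x_j,Re^{-\alpha n_j})\subset D_{v_j'}$. There is a compact $Y\subset\X$ such that $\overline D\subset Y\otimes w$ for all $w\in\alb^k$, since these maps are open and surjective. Hence the ball lies in $\Phi_{v_j}(Y)$. Enlarging $Y$ takes care of the finitely many words of length less than $k$. This proves (2). It also shows that every bounded subset of $L$ lies in a set $q(Y)$, so the metric is proper.
\end{proof}

If $n_j\to\infty$, we call $L$ a \emph{tangent space} of $\J$. Every ball of $L$ again lies in a continuum of comparable diameter. By (3), the natural map $L\arr\J$ is bi-Lipschitz near the image of any free point. Thus an open subset of a tangent space always contains a bi-Lipschitz copy of an open subset of $\J^0$.

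\subsection{Topological dimension}

We use the following standard facts, see~\cite{Engelking}. A compact metric space $Z$ of dimension $d$ has an \emph{essential family}. This consists of pairs $(A_i,B_i)$, $i=1,\ldots,d$, of disjoint closed sets such that any $d$ closed sets separating $A_i$ from $B_i$, one for each $i$, have a common point.

A map $u:Z\arr\R^d$ is \emph{essential} over a closed cube $I$ if its restriction to $u^{-1}(\partial I)$ has no continuous extension $u^{-1}(I)\arr\partial I$. In this case $u(Z)\supset I$, and $u$ is essential over every smaller cube. Moreover, if $u^{-1}(I)$ is a finite disjoint union of closed sets, then $u$ is essential on one of them. A map $u:Z\arr[0,1]^d$ with $u^i=0$ on $A_i$ and $u^i=1$ on $B_i$, for an essential family, is essential over $[0,1]^d$.

From now on $d=\dim\J$, and $d\ge2$. Every non-empty open subset of $\J$ has dimension $d$. Indeed, some $\si^n$ maps it onto $\J$, and open finite-to-one maps of locally compact separable metric spaces preserve dimension~\cite[Theorem 1.12.8]{Engelking}.

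\subsection{Combinatorial modulus}

The \emph{length} of a continuum $\gamma\subset\J$ with respect to a weight $\rho:\alb^n\arr[0,\infty)$ is the sum of $\rho(v)$ over the cells $D_v$ meeting $\gamma$. For a family $\mathcal F$ of continua, $\Mod_n(\mathcal F)$ is the infimum of $\|\rho\|_d^d$ over the weights giving length at least $1$ to every member of $\mathcal F$. It is monotone and subadditive. Let $\Mod_n(E,F)$ be the modulus of the family of continua meeting both $E$ and $F$. Since $\J$ is locally path connected, using curves gives the same number.

\begin{defi}
The space $\J$ is \emph{combinatorially $d$-Loewner} if it satisfies the following conditions.
\begin{itemize}
\item[(L1)] For every $t$ there is $c(t)>0$ such that $\Mod_n(E,F)\ge c(t)$ whenever $E,F$ are continua of diameter at least $r\ge e^{-\alpha n}$ with $\dist(E,F)\le tr$.
\item[(L2)] The moduli $\Mod_n(\overline B(x,r),\J\setminus B(x,2r))$, for $x\in\J$ and $r\ge e^{-\alpha n}$, are uniformly bounded.
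\end{itemize}
\end{defi}

This is the property of~\cite{BourdonKleiner} with exponent $d$, the upper bound being stated for annuli. Condition (L2) improves itself to
\begin{equation}\label{eq:series}
\Mod_n(\overline B(x,r),\J\setminus B(x,2^kr))\le Ck^{1-d}\qquad(r\ge e^{-\alpha n}).
\end{equation}
To see this, take weights for the $k$ dyadic annuli, restrict each to the cells meeting its closed annulus, and average them. Each cell meets a bounded number of the annuli.

Two cells of the same level are \emph{adjacent} if they intersect. For a function $f$ on cells, let $|\nabla f|(v)$ be the maximum of $|f(v)-f(w)|$ over the cells adjacent to $D_v$. A continuum meeting a cell with $f\le a$ and a cell with $f\ge b$ has $|\nabla f|$-length at least $b-a$. The next lemma is a converse.

\begin{lemma}\label{lem:potential}
Let $A$ and $B$ be disjoint subsets of a set $S$ of cells of level $n$. Suppose that the union of every chain of adjacent cells in $S$ from $A$ to $B$ has $\rho$-length at least $1$. Then there is $f:S\arr[0,1]$ equal to $0$ on $A$ and to $1$ on $B$ with $\|\nabla f\|_d\le C\|\rho\|_d$.
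\end{lemma}

\begin{proof}
Let $\hat\rho(v)$ be the sum of $\rho$ over the cells at most two steps from $D_v$. Let $f(v)$ be the minimum of $1$ and of the sums $\hat\rho(v_1)+\cdots+\hat\rho(v_k)$ over the chains $v_0,\ldots,v_k=v$ in $S$ with $v_0\in A$. Then $|f(v)-f(w)|\le\max(\hat\rho(v),\hat\rho(w))$ for adjacent cells, and the adjacency graph has bounded degree.
\end{proof}

\section{Conformal rigidity of the limit space}

\subsection{The classification}

\begin{defi}
A \emph{Euclidean model} is the self-map of $\R^d/\Gamma$ induced by an expanding similarity $A$ of $\R^d$, where $\Gamma$ is a discrete co-compact group of isometries and $A\Gamma A^{-1}\le\Gamma$.

A \emph{spherical model} is a post-critically finite rational or anti-rational map with Julia set $\widehat\C$, or the map it induces on the quotient of $\widehat\C$ by an anti-conformal involution commuting with it.
\end{defi}

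\begin{theorem}\label{th:main}
Let $G$ be a finitely generated faithful contracting self-replicating group whose limit space $\J$ has topological dimension $d\ge2$. The following conditions are equivalent.
\begin{enumerate}
\item The conformal gauge of $\J$ contains an Ahlfors $d$-regular metric.
\item The space $\J$ is combinatorially $d$-Loewner.
\item The limit dynamical system is topologically conjugate to a Euclidean model, or $d=2$ and it is conjugate to a spherical model.
\end{enumerate}
\end{theorem}

That (3) implies (1) and (2) follows from known results. The flat or spherical metric of a model is Ahlfors $d$-regular and $d$-Loewner. The model is metrically coarse expanding conformal in the sense of~\cite{HP:cxc}. In the Euclidean case this holds because the components of the preimages of small balls are balls. In the spherical case it follows from the distortion estimates of~\cite[Section 4.2]{HP:cxc}. The map $\si$ is coarse expanding conformal for the visual metric as well~\cite{HP:finite}, and a topological conjugacy between two such systems is quasisymmetric~\cite[Theorem 2.8.2]{HP:cxc}. This gives (1). Finally, a compact space quasisymmetric to a $d$-regular $d$-Loewner space has the combinatorial Loewner property with exponent $d$~\cite[Theorem 2.6]{BourdonKleiner}. This gives (2).

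The rest of this section and Section~\ref{s:singular} prove that each of (1) and (2) implies (3).

\subsection{From moduli to a regular metric}

We say that an open set $V\subset\J$ is \emph{$d$-regular} if it carries a metric $\delta$, quasisymmetric to the visual one, and a measure $m$ such that $m(B_\delta(x,r))\asymp r^d$ for $x$ in any given compact subset of $V$ and all small $r$.

\begin{proposition}\label{pr:regular}
If $\J$ is combinatorially $d$-Loewner, then it has a non-empty $d$-regular open subset.
\end{proposition}

We start with a discrete form of the oscillation estimate for Loewner spaces, compare~\cite{HK}.

\begin{lemma}\label{lem:annulus}
There are $\lambda$ and $C$ with the following property. Let $r\ge\lambda e^{-\alpha n}$, and let $E,F$ be continua meeting both $B(x,r)$ and $\J\setminus B(x,2r)$. Suppose that $E$ is covered by cells of level $n$ on which $f\le a$, and $F$ by cells on which $f\ge b>a$. Then
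\[(b-a)^d\le C\sum|\nabla f|(v)^d,\]
where the sum is over the cells meeting $B(x,\lambda r)\setminus B(x,r/\lambda)$.
\end{lemma}

\begin{proof}
Replace $E$ and $F$ by subcontinua which cross the closed annulus with radii $r$ and $2r$ and lie in it. Then $\Mod_n(E,F)\ge c(4)$. If $\lambda$ is large, then by~\eqref{eq:series} the continua joining $E$ to $F$ and not contained in $B(x,\lambda r)\setminus B(x,r/\lambda)$ have modulus at most $c(4)/2$. The remaining ones have modulus at least $c(4)/2$, and each has $|\nabla f|$-length at least $b-a$.
\end{proof}

\begin{lemma}\label{lem:coordinates}
There exist a continuous surjection $u:\J\arr[0,1]^d$, a finite measure $m$ on $\J$, and constants $\epsilon,\Lambda,C>0$ such that
\begin{equation}\label{eq:osc}
\bigl(\diam u(B(x,r'))\bigr)^d\le\frac{C\,m(B(x,\Lambda r))}{1+\log(r/r')}\qquad\text{for }0<r'\le r\le\epsilon/5.
\end{equation}
Moreover, for every $i$, every point $x$ lies on a continuum of diameter at least $\epsilon$ on which $u^i\ge u^i(x)$, and on one on which $u^i\le u^i(x)$.
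\end{lemma}

\begin{proof}
Choose an essential family $(A_i,B_i)$. After enlarging its sets, we may assume that they are finite unions of cells. Let $\epsilon$ be smaller than the diameters of these cells and than the distances $\dist(A_i,B_i)$.

For large $n$, let $f^i_n:\alb^n\arr[0,1]$ minimize the sum of $|f(v)-f(w)|^d$ over adjacent pairs, subject to being $0$ on the cells meeting $A_i$ and $1$ on the cells meeting $B_i$. By (L2), the continua of diameter at least $\epsilon$ have bounded modulus. By Lemma~\ref{lem:potential}, the measures
\[m_n=\sum_{i}\sum_{v\in\alb^n}|\nabla f_n^i|(v)^d\,\delta_{x_v},\]
where $x_v\in D_v$, have bounded mass.

Fix $i$ and $v$, and write $f=f^i_n$. The component of $v$ in the subgraph $\{f\ge f(v)\}$ contains a cell with a prescribed value. Otherwise we could lower the energy by decreasing $f$ on this component by a small constant. If this cell meets $B_i$, we join to the component the corresponding cell of $B_i$. If it meets $A_i$, then $f(v)=0$ and $f\ge f(v)$ everywhere. In both cases $D_v$ lies in a continuum of diameter at least $\epsilon$ covered by cells with $f\ge f(v)$. The same holds with the inequality reversed.

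Thus Lemma~\ref{lem:annulus} applies at every radius $r''$ between $\lambda e^{-\alpha n}$ and $\epsilon/5$. It bounds the $d$th power of the oscillation of $f$ on $B(x,r'')$ by $Cm_n(B(x,2\lambda r'')\setminus B(x,r''/2\lambda))$, provided $\lambda$ was chosen large. Summing over disjoint annuli with $r'\le r''\le r$, we get~\eqref{eq:osc} for $f_n^i$ and $m_n$ whenever $r'\ge\lambda e^{-\alpha n}$.

Consequently, along a subsequence, the $f^i_n$ converge uniformly to continuous functions $u^i$, and the $m_n$ converge weakly to a measure $m$. Inequality~\eqref{eq:osc} passes to the limit after increasing $\Lambda$. The required continua are Hausdorff limits of those found above. The map $u$ is onto because the family $(A_i,B_i)$ is essential.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:regular}]
Put $\nu=u_*m$. We first prove the following estimate. Let $E$ be a continuum with $0<\diam E\le\epsilon$ and $u(E)\subset\overline B(y,r_1)$. Let $z$ be a point with $\dist(z,E)\le t\diam E$, and suppose that $r_2=|u(z)-y|/\sqrt d$ exceeds $r_1$. Then
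\begin{equation}\label{eq:log}
\Bigl(\log\frac{r_2}{r_1}\Bigr)^d\le C(t)\int_{r_1\le|y'-y|\le r_2}|y'-y|^{-d}\,d\nu(y').
\end{equation}

Some coordinate of $u(z)-y$ has absolute value at least $r_2$. By Lemma~\ref{lem:coordinates}, $z$ lies on a continuum $F$ of diameter at least $\epsilon$ such that $u(F)$ misses $B(y,r_2)$. Let $\psi(y')$ be $\log|y'-y|$ truncated at $\log r_1$ and $\log r_2$, and put $f(v)=\psi(u(x_v))$ for $v\in\alb^n$. By~\eqref{eq:osc},
\[|\nabla f|(v)^d\le C\,l_v^d\,m(B(x_v,Ce^{-\alpha n})),\]
where $l_v$ is the Lipschitz constant of $\psi$ on the image under $u$ of the cells adjacent to $D_v$. These balls have bounded overlap, and $u$ is uniformly continuous. Hence $\limsup_n\|\nabla f\|_d^d$ is at most a constant times the integral in~\eqref{eq:log}. Every continuum joining $E$ to $F$ has $|\nabla f|$-length at least $\log(r_2/r_1)-o(1)$. So (L1) gives~\eqref{eq:log}.

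By the Lebesgue differentiation theorem, there is $y\in(0,1)^d$ such that the measures $Y\mapsto r^{-d}\nu(y+rY)$ converge, as $r\to0$, to a finite multiple $\kappa$ of Lebesgue measure. In particular, $\nu(B(y,r))\le Kr^d$ for some $K$ and all $r$. The fiber $u^{-1}(y)$ is a non-empty proper closed subset of $\J$. Let $x$ be a point of its boundary. Choose $v_j\in\alb^j$ with $x\in\Phi_{v_j}(\til)$, and put $r_j=\max_{D_{v_j}}|u-y|$. Then $r_j>0$ and $r_j\to0$.

Let $L$ be the tangent space given by Lemma~\ref{lem:tangent}, and put
\[u_j=(u\circ\iota_j-y)/r_j,\qquad \mu_j=r_j^{-d}\iota_j^*m.\]
For our point $y$, the integral in~\eqref{eq:log} is at most $CK(1+\log(r_2/r_1))$. Since $d>1$, applying~\eqref{eq:log} to $E=D_{v_j}$ shows that the maps $u_j$ are locally uniformly bounded. The bound on $\nu$ then shows that the measures $\mu_j$ are locally uniformly bounded, and~\eqref{eq:osc} shows that the $u_j$ are equicontinuous. Pass to limits $u_\infty$ and $\mu$. The map $u_\infty$ is not constant, since it takes both the value $0$ and a value of norm $1$ on $q(\overline D)$.

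Write $\omega(z,r)=\diam u_\infty(B(z,r))$. Inequality~\eqref{eq:osc} and the choice of $y$ give, respectively,
\begin{equation}\label{eq:two}
\omega(z,r)^d\le C\mu(B(z,2\Lambda r)),\qquad \mu(B(z,r))\le C\omega(z,r)^d.
\end{equation}
Let $E\subset L$ be a continuum containing $z$, of diameter at least $r/t$. Apply~\eqref{eq:log} to $\iota_j(E)$, to the image of any point of $B(z,r)$, and to the center $y+r_ju_\infty(z)$. Take for $r_1/r_j$ any fixed number greater than $\diam u_\infty(E)$. The integral tends to $C\kappa\log(r_2/r_1)$, so the ratio $r_2/r_1$ is bounded in terms of $t$. Therefore
\begin{equation}\label{eq:continua}
\omega(z,r)\le C(t)\diam u_\infty(E).
\end{equation}

Every ball $B(z,r)$ contains a continuum through $z$ of diameter at least $r/2$. Hence~\eqref{eq:continua} implies $\omega(z,2r)\le C\omega(z,r)$. In particular, $\omega$ is positive. By~\eqref{eq:two}, $\mu(B(z,r))\asymp\omega(z,r)^d$, and $\mu$ is doubling.

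Let $\delta(z,z')$ be the infimum of $\diam u_\infty(E)$ over the continua $E$ containing $z$ and $z'$. It satisfies the triangle inequality. Since balls lie in continua of comparable diameter, \eqref{eq:continua} gives
\[\delta(z,z')\asymp\omega(z,|z-z'|)\asymp\mu(B(z,|z-z'|))^{1/d}.\]
For a doubling measure on a connected space, such a metric is quasisymmetric to the original one and $\mu(B_\delta(z,r))\asymp r^d$. This is the David--Semmes deformation, see~\cite[Chapter 14]{Heinonen}. It remains to recall that $L$ contains a bi-Lipschitz copy of an open subset of $\J$ as an open set.
\end{proof}

\subsection{From a regular metric to a Euclidean chart}

\begin{proposition}\label{pr:chart}
If $\J$ has a non-empty $d$-regular open subset, then some non-empty open subset of $\J^0$ is quasisymmetrically homeomorphic to an open subset of $\R^d$.
\end{proposition}

\begin{proof}
Let $V,\delta,m$ be as in the definition. Choose a compact $Z\subset V$ of dimension $d$ and a compact neighborhood $Z'\subset V$ of it. Using an essential family in $Z$, choose a $\delta$-Lipschitz map $u:V\arr[0,1]^d$ that is essential on $Z$. Put $\nu=u_*(m|_{Z'})$. Let $I(y,r)$ be the closed cube with center $y$ and side $2r$.

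For almost every $y\in(0,1)^d$ the ratios $\nu(I(y,r))/r^d$ are bounded. Fix such a point $y$, and let $r$ be small. The $\delta$-balls of radius $r/2$ around an $r$-separated subset of $Z\cap u^{-1}(I(y,r))$ are disjoint, and are mapped into $I(y,Cr)$. So such a subset has at most $N=N(y)$ points. It follows that $Z\cap u^{-1}(y)$ is finite, and that $Z\cap u^{-1}(I(y,r))$ is a disjoint union of finitely many closed sets of diameter at most $2Nr$.

We can therefore choose, for all large $k$, nested closed sets of diameter at most $2N2^{-k}$ such that $u$ is essential on the $k$th of them over $I(y,2^{-k})$. The $k$th set is mapped onto this cube. Their common point $x\in Z$ satisfies $u(x)=y$ and, for some integer $M$, has the following properties.
\begin{itemize}
\item[(a)] Every $y'$ with $|y'-u(x)|\le1/M$ has a preimage $x''\in Z$ with $\delta(x,x'')\le M|y'-u(x)|$.
\item[(b)] No other point of $Z\cap B_\delta(x,1/M)$ has the same image as $x$.
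\end{itemize}
Hence, for some $M$, there are sets $P$ of arbitrarily small diameter that consist of points satisfying (a) and (b) and for which $u(P)$ is not a null set.

Let $P$ be small enough, and let $x,x'\in P$. Apply (a) at $x$ to $y'=u(x')$. By (b) at $x'$, the resulting point $x''$ is $x'$. Thus $u$ is bi-Lipschitz on $P$, and hence on $\overline P$. The measure $m$ is comparable to the Hausdorff $d$-measure of $\delta$. So there is a density point $x$ of $\overline P$ such that $u(x)$ is a density point of $u(\overline P)$.

Take a tangent space $L$ at $x$, and let $r_j$ be the $\delta$-diameter of $B(x,e^{-\alpha n_j})$. By quasisymmetry, a subsequence of the metrics $\iota_j^*\delta/r_j$ converges to a metric $\delta_\infty$ quasisymmetric to the metric of $L$. We may assume that the maps $(u\circ\iota_j-u(x))/r_j$ converge too. The sets $\iota_j^{-1}(\overline P)$ become dense in $L$, so the limit map is bi-Lipschitz for $\delta_\infty$. The rescaled sets $u(\overline P)$ become dense in $\R^d$, and the preimages in $\overline P$ of bounded sets stay bounded, so it is onto. Thus $L$ is quasisymmetric to $\R^d$. Restricting to a small neighborhood of the image of a free point finishes the proof.
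\end{proof}

\subsection{An invariant conformal structure}

Conformal maps are allowed to reverse orientation. They are M\"obius if $d\ge3$, and holomorphic or anti-holomorphic if $d=2$. For the facts about quasiconformal maps used below, see~\cite{IM}.

\begin{proposition}\label{pr:conformal}
Suppose that the conclusion of Proposition~\ref{pr:chart} holds. Then there exist a tangent space $L=\X/H$ and a quasisymmetric homeomorphism $\phi_\infty:L\arr\R^d$ with the following property. Put $Q=\phi_\infty\circ q$ and $Q_w(\xi)=Q(\xi\otimes w)$. Then $Q_w\circ Q^{-1}$ is conformal near every free point, for every $w\in\bim^*$.
\end{proposition}

Here $Q^{-1}$ is the local inverse of $Q$ at the given free point.

\begin{proof}
Let $\phi:V\arr\R^d$ be the chart. Consider the pseudogroup generated by the maps $\Phi_{v'}\circ(\Phi_v|_U)^{-1}$, where $v,v'\in\bim^*$ and $U$ is an adapted neighborhood of a free point. It is generated by countably many maps. By~\eqref{eq:ell}, each of its germs changes $\ell_G$ by an additive constant. Hence its elements with domain and range in $V$ are uniformly quasiconformal in the chart $\phi$.

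Following~\cite{Sullivan,Tukia}, pull back the standard conformal structure by all germs at a point, and take the circumcenter of the resulting bounded subset of $\mathrm{SL}_d(\R)/\mathrm{SO}(d)$. This gives a bounded measurable invariant conformal structure $\sigma$ on $\phi(V)$. Let $\phi(x)$ be a point of approximate continuity of $\sigma$. After composing $\phi$ with a linear map, we may assume that $\sigma$ is standard there.

Take a tangent space $L$ at $x$, and put $r_j=\diam\phi(B(x,e^{-\alpha n_j}))$. A subsequence of the maps $(\phi\circ\iota_j-\phi(x))/r_j$ converges to a quasisymmetric embedding $\phi_\infty$. It is onto because $\phi(V)$ is open. The rescaled structures converge to the standard one locally in measure.

Let $U$ be an adapted neighborhood of a free point. The map $\gamma=Q_w\circ(Q|_U)^{-1}$ is the locally uniform limit of the rescalings $\gamma_j$ of the maps
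\[\phi\circ\Phi_{w\otimes v_j}\circ(\phi\circ\Phi_{v_j}|_U)^{-1}.\]
These preserve $\sigma$. By Gehring's higher integrability theorem, the Jacobians of $\gamma_j$ and $\gamma_j^{-1}$ are locally equi-integrable. So the dilatations of $\gamma_j$ tend to $1$ in measure, and for every ball $B$ compactly contained in $Q(U)$ we get
\[\int_B\|D\gamma\|^d\le\liminf_j\int_B\|D\gamma_j\|^d=\lim_j|\gamma_j(B)|=|\gamma(B)|.\]
Hence $\gamma$ is $1$-quasiconformal, and so conformal.
\end{proof}

\section{The singular set}\label{s:singular}

Assume (1) or (2) of Theorem~\ref{th:main}, and let $Q$ be as in Proposition~\ref{pr:conformal}. By~\eqref{eq:homeo}, every $Q_w$ identifies $\X/H_w$ with $\R^d$. Define $p:\R^d\arr\J$ by $p\circ Q=\pi$. It is open, and its fibers are closed and discrete. For $i\in\{0,1\}$ consider the closed relation
\[R_i=\{(y,y')\;:\;p(y')=\si^i(p(y))\}=\{(Q_w(\xi),Q(\xi))\;:\;\xi\in\X,\ w\in\bim^{\otimes i}\}.\]
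Call $y$ \emph{regular} for $R_i$ if $\si^i(p(y))\in\J^0$. Near a pair $(y,y')\in R_i$ with regular $y$, the relation is the graph of a conformal map. Let $\varepsilon(y,y')=\pm1$ according to whether this map preserves or reverses orientation. Such pairs are dense in $R_i$. We have to understand $R_i$ over the other points.

\subsection{Traces over the branches}

For $a\in\bim^*$, it follows from~\eqref{eq:ell} and quasisymmetry that $Q_w(D\otimes a)$ contains the $cr$-neighborhood of $Q_w(\til\otimes a)$, where $r$ is the diameter of $Q_w(D\otimes a)$. For the same reason it contains a ball of radius $cr$ inside $Q_w((D\cap\X^0)\otimes a)$. By Lemma~\ref{lem:free} this ball consists of regular points. Hence the set of non-regular points has no density points, and so has measure zero.

For a compactly supported smooth function $\psi$ on $\R^d$ and a regular point $y$, put
\[T^\pm\psi(y)=\sum_{(y,y')\in R_i,\ \varepsilon(y,y')=\pm1}\psi(y').\]

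\begin{proposition}\label{pr:trace}
The functions $T^\pm\psi$ extend to continuous functions of class $W^{1,d}_{\mathrm{loc}}(\R^d)$.
\end{proposition}

The main point is that the number of branches of each sign does not jump.

\begin{lemma}\label{lem:transfer}
Let $O\subset\X$ be a connected open set with a finite stabilizer $K_O$, disjoint from its other translates. Let $w\in\bim^{\otimes i}$ and $g\in G$. Then the sum
\[\sum_{h\in K_O}\varepsilon\bigl(Q_w(\zeta),Q(\zeta\cdot hg)\bigr)\]
is the same for all free points $\zeta\in O$.
\end{lemma}

\begin{proof}
We use cohomology with compact supports and coefficients in $\Q$. If a finite group acts on a locally compact Hausdorff space, then the cohomology of the quotient is naturally isomorphic to the invariant part of the cohomology of the space~\cite[II.19]{Bredon}.

The maps $Q_w$ and $Q_g$ identify the quotients of $O$ by the groups $K_1=K_O\cap H_w$ and $K_2=K_O\cap H_g$ with connected open subsets of $\R^d$. Define $\theta:H^d_c(O)\arr\Q$ by summing a class over $K_2$ and evaluating the result on the fundamental class of $Q_g(O)$. The functional $\Theta=\sum_{h\in K_O}\theta\circ h_*$ is $K_O$-invariant.

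Let $\beta_\zeta\in H_c^d(O)$ be the class of a small open disc around a free point $\zeta$, oriented by $Q_w$. Then $\theta(h_*\beta_\zeta)=\varepsilon(Q_w(\zeta),Q(\zeta\cdot hg))$. So the sum in the statement is $\Theta(\beta_\zeta)$. On the other hand, $\sum_{h\in K_1}h_*\beta_\zeta$ is the pullback $\beta$ of the generator of $H^d_c(Q_w(O))$, which does not depend on $\zeta$. Hence $\Theta(\beta_\zeta)=\Theta(\beta)/|K_1|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:trace}]
We work near a point $y_0$. If the support of $\psi$ contains no $y'$ with $(y_0,y')\in R_i$, then $f=T^\pm\psi$ vanishes near $y_0$. Using a partition of unity, we may therefore assume that $y_0=Q_w(\xi)$ for some $w\in\bim^{\otimes i}$, and that $\psi$ is supported in $Q(U)$ for an adapted neighborhood $U$ of $\xi$. Put $K=G_\xi$. For a free point $\zeta\in U$, the number $|K\cap H|\,f(Q_w(\zeta))$ is the sum of $\psi(Q(\zeta\cdot h))$ over the $h\in K$ for which $\varepsilon(Q_w(\zeta),Q(\zeta\cdot h))$ has the chosen sign.

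Let $O_0\subset U$ be open and connected, and let $O$ be the component of $O_0\cdot K$ containing it. By Lemma~\ref{lem:transfer}, the number of terms coming from each coset $K_Og\subset K$ is the same for all free $\zeta\in O_0$. For these terms the points $Q(\zeta\cdot h)$ lie in $Q(O\cdot g)$, and $O\cdot g$ is a connected union of translates of $O_0$. Consequently, on the regular points of $Q_w(O_0)$,
\begin{equation}\label{eq:traceosc}
\osc f\le C\sum_{h\in K}\diam Q(O_0\cdot h).
\end{equation}
Taking for $O_0$ small neighborhoods of points, we see that $f$ extends continuously to $Q_w(U)$.

Now let $U'$ be a neighborhood of $\xi$ compactly contained in $U$, and let $k$ be large. Consider the $a\in\bim^{\otimes k}$ for which $\til\otimes a$ meets $U'$. Put $S_a=Q_w(D\otimes a)$ and $r_a=\diam S_a$. The sets $Q(D\otimes a\cdot h)$ lie in $Q(U)$, have bounded overlap, and contain balls comparable to their diameters. So~\eqref{eq:traceosc} gives $\sum_a(\osc_{S_a}f)^d\le C$, independently of $k$. The sets $S_a$ also have bounded overlap. Hence the functions
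\[F_k=\sum_a r_a^{-1}(\osc_{S_a}f)\,\mathbf 1_{S_a}\]
are bounded in $L^d$.

Let $[y,y']\subset Q_w(U')$ be a segment longer than $\max_a r_a$. It is covered by the sets $Q_w(\til\otimes a)$, and it spends length at least $cr_a$ in $S_a$ whenever it meets $Q_w(\til\otimes a)$. Therefore $|f(y)-f(y')|\le C\int_{[y,y']}F_k$. Integrating over parallel segments, we get $\|f(\cdot+e)-f\|_{L^d}\le C|e|$ near $y_0$ for all small vectors $e$. Since $d>1$, this means that $f\in W^{1,d}$ near $y_0$.
\end{proof}

Thus $T^\pm\psi(y)=\int\psi\,d\nu^\pm_y$ for measures $\nu^\pm_y$ depending continuously on $y\in\R^d$. They are limits of counting measures, so they are \emph{divisors}, that is, locally finite sums of unit point masses. The support of $\nu_y^++\nu_y^-$ is the whole fiber of $R_i$ over $y$, since the regular pairs are dense in $R_i$.

\subsection{Dimension at least three}

\begin{lemma}\label{lem:liouville}
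Let $d\ge3$, and let $y\mapsto\nu_y$ be a continuous map from a domain $W\subset\R^d$ to divisors of degree $N\ge1$ in $\R^d$. Suppose that $y\mapsto\int\psi\,d\nu_y$ is in $W^{1,d}_{\mathrm{loc}}$ for every smooth compactly supported $\psi$. Suppose also that on an open set of full measure $\nu_y$ is locally of the form $\sum_j\delta_{\gamma_j(y)}$, with orientation preserving M\"obius maps $\gamma_j$. Then it is of this form on all of $W$.
\end{lemma}

\begin{proof}
We use induction on $N$. Let $Z$ be the closed set of points where $\nu_y$ is supported at one point.

If $Z=W$, which includes the case $N=1$, then $\nu_y=N\delta_{f(y)}$ for a non-constant continuous map $f\in W^{1,d}_{\mathrm{loc}}$ with $\|Df\|^d=\det Df$ almost everywhere. By Liouville's theorem in the form due to Gehring and Reshetnyak~\cite{IM}, $f$ is M\"obius.

Otherwise, let $\Omega$ be a component of $W\setminus Z$. Near each point of $\Omega$ the divisor splits into divisors of smaller degree, which satisfy the hypotheses. By induction it is locally given by M\"obius maps. Their multiset is locally unique, and hence constant on $\Omega$. Denote it by $\gamma_1,\ldots,\gamma_N$, where we may assume that $\gamma_1\ne\gamma_2$. These two maps agree on $\partial\Omega\cap W\subset Z$. The set $Y$ on which two different orientation preserving M\"obius maps agree is contained in a round sphere or an affine subspace of codimension two. So $W\setminus Y$ is connected, and $\Omega\supset W\setminus Y$. The formula extends to $W$ by continuity.
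\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} for $d\ge3$]
Apply Lemma~\ref{lem:liouville} to the part of $\nu_y^+$ near a given point, and to the reflected image of the part of $\nu_y^-$. We see that near each of its points $R_i$ is a finite union of graphs of M\"obius maps.

Let $\gamma$ be one of these maps. Consider the set of points of $\R^d\setminus\{\gamma^{-1}(\infty)\}$ near which the graph of $\gamma$ lies in $R_i$. It is open. It is also closed: at a limit point $y$ we have $(y,\gamma(y))\in R_i$, and $\gamma$ must be one of the finitely many maps describing $R_i$ there. Therefore $p\circ\gamma=\si^i\circ p$ on all of $\R^d\setminus\{\gamma^{-1}(\infty)\}$.

The sets $Q(\til\cdot g)$, $gH\in G/H$, form a locally finite compact cover of $\R^d$, and $p$ maps each of them onto $\J$. So $p$ has no limit at infinity. It follows that $\gamma$ has no finite pole, that is, $\gamma$ is a similarity.

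Let $\Gamma$ be the group of similarities satisfying $p\circ\gamma=p$. The case $i=0$ shows that its orbits are the fibers of $p$. These are closed and discrete, so $\Gamma$ consists of isometries. It is discrete, since $p$ is locally injective at regular points. Thus $\J=\R^d/\Gamma$, and $\Gamma$ is co-compact.

The case $i=1$ gives a similarity $A$ with $p\circ A=\si\circ p$. Then $A\Gamma A^{-1}\le\Gamma$. The index of this subgroup is the number $|\alb|\ge2$ of preimages of a generic point under $\si$. It is also the $d$th power of the ratio of $A$. Hence $A$ is expanding.
\end{proof}

\subsection{Two-dimensional case}

\begin{proof}[Proof of Theorem~\ref{th:main} for $d=2$]
Let $\widehat L=\C\times\{1,-1\}$, where the second copy has the conjugate complex structure. Let $\tau$ be the anti-holomorphic involution exchanging the copies. We regard $p$ as a map on $\widehat L$. For $a=(y,\eta)$ and $i\in\{0,1\}$, let $\nu^i_a$ be the divisor on $\widehat L$ equal to $\nu_y^+$ on the copy $\eta$ and to $\nu_y^-$ on the copy $-\eta$, both taken for the relation $R_i$.

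If $a$ is regular, then $\nu^i_a$ is the counting measure on the set of points $b$ for which there is a holomorphic germ $\gamma$ from $a$ to $b$ with $p\circ\gamma=\si^i\circ p$. By Proposition~\ref{pr:trace} and Weyl's lemma we have the following.
\begin{itemize}
\item[$(*)$] If $\psi$ is holomorphic near $b_0$, then its sum over the part of $\nu_a^i$ near $b_0$ is a holomorphic function of $a$ near any given point $a_0$.
\end{itemize}

Let $S$ be the set of divisors $\nu_a^0$, with the topology of weak convergence, and let $P(a)=\nu_a^0$. The fiber of $P$ through $a$ is the support of $\nu^0_a$. This is clear for regular points and follows for the others by continuity. Hence $P$ is continuous and open. The space $S$ is Hausdorff, and it is compact as the image of $Q(\til)\times\{1,-1\}$. The involution $\tau$ descends to $S$, and $S/\tau=\J$.

Call a function on an open subset of $S$ holomorphic if its composition with $P$ is. Let us find a local coordinate at $P(a_0)$. Let $z$ be a coordinate centered at $a_0$, and let $e$ be the multiplicity of $a_0$ in $\nu^0_{a_0}$. Let $\sigma_1(a),\ldots,\sigma_e(a)$ be the elementary symmetric functions of the $e$ points of $\nu^0_a$ near $a_0$. They are holomorphic by $(*)$, vanish at $a_0$, and are constant on the fibers of $P$. For regular $a$ the $e$ points are distinct, so each $\sigma_j$ vanishes to order at least $e$. The point $a$ is one of the $e$ points, so
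\[z^e-\sigma_1z^{e-1}+\cdots+(-1)^e\sigma_e=0.\]
Hence $\sigma_e$ vanishes to order exactly $e$. Its fibers near $a_0$ are then the fibers of $P$, first at regular points and then everywhere by continuity. So $\sigma_e$ induces a homeomorphism of a neighborhood of $P(a_0)$ onto a disc. By $(*)$, its composition with $P$ is holomorphic near the other points of the fiber too. Thus $S$ is a compact Riemann surface. It is either connected or has two components exchanged by $\tau$.

For regular $a$, the divisor $\nu^1_a$ is a point of $S$ and depends only on $P(a)$. By continuity this holds for all $a$. We get a continuous map $\hat\si:S\arr S$ that commutes with $\tau$ and induces $\si$. It is holomorphic by $(*)$, applied to a local coordinate of $S$, and it has degree $|\alb|\ge2$. If $S$ has two components, then $\J$ is one of them, and $\si$ is holomorphic or anti-holomorphic on it. By the Riemann--Hurwitz formula, the components of $S$ are tori or spheres.

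In the case of tori, $\hat\si$ and $\tau$ are affine, and we get a Euclidean model.

In the case of spheres, we have to check that $\hat\si$ is post-critically finite. Let $U$ be an adapted neighborhood of $\xi\in\X$, and put $K=G_\xi$. The components of $\si^{-n}(\pi(U))$ are the sets $\Phi_v(U)$ for $v\in\alb^n$. On such a component $\si^n$ is the natural map $U/(K\cap G_v)\arr U/K$. So only finitely many maps occur, up to a homeomorphism of the domain.

The local degree of $\hat\si^n$ is determined by the topological type of the germ of $\si^n$. Indeed, it equals the generic number of nearby preimages under $\si^n$, divided by two if an interior point of $\J$ is mapped to a boundary point. Hence the critical values of all the iterates have only finitely many images in $\pi(U)$. By compactness, $\hat\si$ is post-critically finite.

Finally, every open subset of $\J$ is mapped onto $\J$ by an iterate of $\si$. So there are no attracting cycles, and the Julia set is the whole sphere.
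\end{proof}

\section{Manifolds, coverings and examples}

\subsection{Limit spaces that are manifolds}

\begin{theorem}\label{th:manifolds}
Suppose that $\J$ is a topological manifold of dimension $d\ge2$, possibly with boundary. Then $\si$ is conjugate to a Euclidean or spherical model if and only if condition {\rm(L2)} holds.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:main}, it is enough to deduce (L1) from (L2). We use~\cite[Proposition 2.9]{BourdonKleiner}, by which (L1) follows from the next condition. For every $t$ there are $M$ and $c>0$ such that, for any two balls of radius $r\ge e^{-\alpha n}$ at distance at most $tr$, the continua of diameter at most $Mr$ joining them have $\Mod_n\ge c$.

Suppose that this fails for some $t$. Then there are balls $B_j,B_j'$ of radius $r_j$ and levels $n_j$ for which the modulus with $M=j$ tends to zero. We have $r_je^{\alpha n_j}\to\infty$, since otherwise the balls would be joined by a continuum meeting a bounded number of cells.

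Apply Lemma~\ref{lem:tangent} at the centers of $B_j$ and at the scales $r_j$. The space $L$ is a connected $d$-manifold, since the maps $\iota_j$ are open on the interiors of their domains. Any two of its interior points lie in a common Euclidean chart. So there is an embedded cube $I\subset L$ such that, for large $j$, the first pair of opposite faces of $\iota_j(I)$ lies in $B_j$ and $B_j'$.

Apply Lemma~\ref{lem:potential} to the cells of level $n_j$ meeting $\iota_j(I)$. We get functions $f^1,\ldots,f^d$ such that $f^k$ is $0$ and $1$ on the cells meeting the two faces of the $k$th pair. By our assumption we may choose them with $\|\nabla f^1\|_d\to0$, and by (L2) with the other norms bounded.

A partition of unity subordinate to the cells turns $(f^1,\ldots,f^d)$ into a continuous map $\iota_j(I)\arr[0,1]^d$ that takes faces to the corresponding faces. This map is onto. The image of the cell $D_v$ lies in a box with sides $2|\nabla f^k|(v)$. We now compare volumes, as in the length--volume inequalities of~\cite{Kinneberg}:
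\[1\le2^d\sum_v\prod_k|\nabla f^k|(v)\le2^d\prod_k\|\nabla f^k\|_d\to0.\]
This is a contradiction.
\end{proof}

\subsection{Unbranched coverings}

The next statement resembles the Gromov--Shub theorem on expanding maps, but the space is not assumed to be a manifold, or even locally simply connected.

\begin{corollary}
Suppose that $\si$ is a covering map and that the conditions of Theorem~\ref{th:main} hold. Then $\J$ is a closed flat manifold and $\si$ is conjugate to an expanding similarity of it.
\end{corollary}

\begin{proof}
The sphere, the disc and the projective plane have non-zero Euler characteristic, so they have no self-coverings of degree greater than one. Hence the model is Euclidean. Suppose that a point $y$ has a non-trivial stabilizer in $\Gamma$. The sets $A^{-n}\Gamma y$ become dense, so one of them contains a point with trivial stabilizer. At the image of this point $\si^n$ is not locally injective, which is a contradiction. So $\Gamma$ acts freely.
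\end{proof}

\subsection{Examples}

\begin{example}\label{ex:tori}
An expanding integer matrix $M$ makes $\Z^d$ a contracting self-replicating group whose limit dynamical system is the endomorphism $M$ of the torus. A conjugacy preserves the action on the fundamental group. So the conditions of Theorem~\ref{th:main} hold if and only if $M$ is linearly conjugate to a similarity.

For $M=\left(\begin{smallmatrix}2&1\\0&2\end{smallmatrix}\right)$ the conformal dimension is $2$, see~\cite{HP:minimal}, but the system is not conjugate to a model. Thus attainment cannot be dropped from condition (1).
\end{example}

\begin{example}
The limit dynamical system of the Grigorchuk group is the tent map~\cite{nek:book}. The direct product of $d$ copies of this group acts on words over the product alphabet. Its limit dynamical system is the Euclidean model on the cube, with $\Gamma=D_\infty^d$ and $A(y)=2y$. The group has intermediate growth. So Theorem~\ref{th:main} determines the limit dynamical system, but it does not force $G$ to be crystallographic. Here the singular set separates $\R^d$ and the relation $R_0$ has branches of both signs, as allowed in Section~\ref{s:singular}.
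\end{example}

\end{document}
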